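# Higher Colmez formulas for non-abelian Artin characters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Maillot and Rössler extended Colmez's conjecture to all degrees: the $k$-th arithmetic Chern character of an eigenbundle of an abelian scheme should be given by logarithmic derivatives of Artin $L$-functions at $1-k$. We prove the numerical form of this conjecture for every $k\ge2$, every field of endomorphisms and every embedding of definite signature. On compact PEL Shimura varieties we also prove it at all embeddings for even $k$, against tautological classes. No averaging over embeddings is needed, and every Artin character with $L(1-k,\chi)\neq0$ occurs. As an application we compute the arithmetic volume of the compact quaternionic forms of Hilbert modular varieties in every dimension. All formulas hold up to rational multiples of logarithms of specified bad primes.

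## 1. Introduction

### Previous results

Colmez [Co] conjectured that heights of CM abelian varieties are given by the numbers $L'(0,\chi)/L(0,\chi)$. The abelian case is due to Colmez and Obus [Co, Ob]. Yang [Ya] proved the first non-abelian cases by intersection theory on Hilbert modular surfaces. The average over CM types was proved in [AGHM, YZ].

Maillot and Rössler [MR1, MR2] made this the case $k=1$ of a conjecture about $L'(1-k,\chi)/L(1-k,\chi)$. For $k\geq2$, the results I know are of two kinds.

* The arithmetic Lefschetz formula treats Dirichlet characters [Kö, MR2].
* Arithmetic volumes are known for modular and Shimura curves [Kü, KRY, Yu], Hilbert modular surfaces [BBK], orthogonal Shimura varieties over $\mathbb Q$ [Hö], and unitary ball quotients [BH, Gu]. They involve only Dedekind zeta functions and quadratic Hecke characters.

General Artin characters have been reached over function fields [FYZ]. Here we reach them over number fields.

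### The conjecture

Let $E$ be a totally real or CM field with discriminant $d_E$ and Galois closure $\tilde E$. Put $G=\mathrm{Gal}(\tilde E/\mathbb Q)$ and $I=\mathrm{Hom}(E,\tilde E)$. Let $c\in G$ be complex conjugation, and write $\bar\sigma=c\sigma$. Let $K\supset\tilde E$ be a Galois number field.

Let $\mathcal Y$ be a regular integral scheme, projective and flat over $O_K$, with generic fibre $Y$ of dimension $n$. Let $\mathcal A/\mathcal Y$ be an abelian scheme with an action of $O_E$ and a polarization $\lambda$ whose Rosati involution induces $c$ on $E$.

Write $\omega$ and $\eta$ for the Hodge bundles of $\mathcal A$ and $\mathcal A^\vee$. Thus $H=\omega\oplus\eta^\vee$ is the first Hodge cohomology of $\mathcal A$, and we give it the Hodge metric of $\lambda$. Over $O_K[1/d_E]$ it is the orthogonal sum of the eigenbundles
$$H_\sigma=\omega_\sigma\oplus\eta_\sigma^\vee\qquad(\sigma\in I).$$
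Extend $\omega_\sigma,\eta_\sigma$ to vector bundles on $\mathcal Y$ in any way, as is possible after an alteration.

Arithmetic intersection numbers are divided by $[K:\mathbb Q]$. We write $x\equiv_N y$ if $x-y\in\sum_{p\mid N}\mathbb Q\log p$. For a class function $f$ on $G$ put
$$Z(s,f)=\sum_{\chi\in\mathrm{Irr}\,G}\langle f,\chi\rangle\frac{L'(s,\chi)}{L(s,\chi)} .$$

Fix $k\ge2$ and $\alpha\in\widehat{\mathrm{CH}}{}^{\,n+1-k}(\mathcal Y)_{\mathbb Q}$. Define
$$m(\rho)=\deg_Y\big(\mathrm{ch}_{k-1}(\omega_\rho)\,\alpha\big),\qquad f_\sigma(g)=\frac1{|G|}\sum_{h\in G}m(hg^{-1}h^{-1}\sigma).$$
On $Y$ we have $\eta_\rho\cong\omega_{\bar\rho}$, and $H_\rho$ is topologically a flat bundle. Hence $m(\bar\rho)=(-1)^km(\rho)$. So $f_\sigma$ involves only characters with $\chi(c)=(-1)^k\chi(1)$, which are exactly those with $L(1-k,\chi)\ne0$.

Written one embedding at a time and tested against $\alpha$, the conjecture takes the following form:
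$$\widehat{\mathrm{ch}}_k(\overline H_\sigma)\cdot\alpha\ \equiv_{d_E}\ -Z(1-k,f_\sigma)-\frac{m(\sigma)}2\sum_{j=1}^{k-1}\frac1j .\tag{MR}$$

### Results

For $\Sigma\subset I$ stable under $c$, let $n_\Sigma$ be the generic rank of the period map of $\bigoplus_{\rho\in\Sigma}H_\rho$. By Griffiths' curvature formula it is the numerical dimension of $\sum_{\rho\in\Sigma}c_1(\omega_\rho)$, so it does not depend on the complex embedding of $K$. A *$\Sigma$-class* is a homogeneous rational polynomial in the arithmetic Chern classes of the $\overline\omega_\rho,\overline\eta_\rho$ with $\rho\in\Sigma$.

Call $\sigma$ *definite* if $\omega_\sigma=0$ or $\omega_{\bar\sigma}=0$. In that case $n_{\{\sigma,\bar\sigma\}}=0$.

**Theorem A.** *If $\sigma$ is definite, then* (MR) *holds for every $k\geq2$ and every $\alpha$. More generally, it holds if $\sigma\in\Sigma$ and $\alpha=\beta\gamma$, where $\beta$ is a $\Sigma$-class with $k+\deg\beta\ge n_\Sigma+2$ and $\gamma$ is arbitrary.*

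View an infinite place $w$ of $E$ as a subset $\{\sigma,\bar\sigma\}$ of $I$.

**Theorem B.** *Let $k$ be even. Suppose that either*

*(a) at most one infinite place of $E$ is not definite, and $\alpha$ is arbitrary; or*

*(b) $n=\sum_wn_w$, as holds on a PEL Shimura variety, and $\alpha$ is an $I$-class.*

*Then* (MR) *holds for every $\sigma$, with $d_E$ replaced by $2d_E\deg\lambda$.*

**Corollary C.** *Let $E$ be a Galois CM field of degree at least $4$, and let $k\ge2$. Let $Y$ be a unitary Shimura variety of signature $(1,k-1)$ at $\sigma$ and definite at the other places. Then for every $g\in G\setminus\{1,c\}$,*
$$\frac{\widehat{\mathrm{ch}}_k(\overline H_{g\sigma})}{\deg\mathrm{ch}_{k-1}(\omega_\sigma)}\equiv_{d_E}-\frac2{|G|}\sum_{\chi(c)=(-1)^k\chi(1)}\overline{\chi(g)}\,\frac{L'(1-k,\chi)}{L(1-k,\chi)} .$$

**Corollary D.** *Let $F$ be totally real of degree $d$, and let $D$ be a totally indefinite quaternion division algebra over $F$. Let $Y$ be a $d$-dimensional Shimura variety of polarized abelian $2d$-folds with $O_D$-action. Metrize $\det\omega$ by $\|s\|^2=(2\pi)^{-2d}|\int s\wedge\bar s|$. With $N=2d_F\,\mathrm N(\mathrm{disc}\,D)\deg\lambda$,*
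$$\frac{\hat c_1(\overline\omega)^{d+1}}{c_1(\omega)^d}\equiv_N-(d+1)\left(\frac23\,\frac{\zeta_F'(-1)}{\zeta_F(-1)}+\frac d3\,\frac{\zeta'(-1)}{\zeta(-1)}+\frac d2\right).$$

For $d=2$ this agrees, after adjusting the weight, with the main term found in [BBK] for Hilbert modular surfaces. For Shimura curves, Theorem B(a) recovers the main term of Yuan's formula [Yu]. Neither result is used below.

**What is not proved.** We do not prove the case $k=1$, which is Colmez's conjecture itself. Our results concern intersection numbers on projective bases, not identities in arithmetic Chow groups.

**Method.** The guiding idea is Colmez's product formula for periods. At every prime $p\le X$ we replace the Hodge bundles by the lattices spanned by the Hodge–Tate map, as in [PS]. A Frobenius functional equation shows that this changes the Chern number by an Euler factor (§2). The modified bundles are almost arithmetically nef (§3, §4). Zhang's inequality then forces their Chern numbers to be $O(X^{-1}\log X)$, and we let $X\to\infty$.

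## 2. The local formula

In §§2–4, $\mathcal Y$ is only required to be normal with smooth generic fibre. Arithmetic Chern numbers are still defined [GS, §2.4]. We pull back freely along alterations and divide all numbers by the degree.

Changing the extensions above $d_E$ does not affect (MR). So after a blow-up we may assume that $\omega_\rho$ and $\eta_\rho$ are locally free quotients of $\omega$ and $\eta$. Put $\mathcal B=\mathcal A\times\mathcal A^\vee$. The letter $\mathcal W$ denotes any one of these quotients of $\omega_{\mathcal B}=\omega\oplus\eta$.

### 2.1. Hodge–Tate lattices

Fix a prime $p$ and compatible roots of unity $\zeta_{p^i}$, and put $\varpi=\zeta_p-1$. Normalize $\mathcal Y$ in an étale cover of $Y$ that trivializes $\mathcal B^\vee[p^2]$ and $\mu_{p^2}$.

A section $y$ of $\mathcal B^\vee[p^2]$ is a homomorphism $\mathcal B[p^2]\to\mu_{p^2}$. It gives a section $y^*(dT/T)$ of $\omega_{\mathcal B}/p^2$. Let $\mathcal W^{(p)}\subset\mathcal W$ be the preimage of the span of these sections in $\mathcal W/p^2$. After a normalized blow-up above $p$, it is locally free. Its formation then commutes with further alterations.

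To study it, fix a place $v\mid p$ of $K$. Let $\mathcal Y^+$ be the normalization of $\mathcal Y\otimes O_{K,(v)}$ in an algebraic closure of its function field. For an affine open $U\subset\mathcal Y^+$, the $p$-adic completion $R$ of $\mathcal O(U)$ is perfectoid. Put
$$\mathbb A=W(R^\flat),\qquad t=[(\zeta_p,\zeta_{p^2},\dots)]-1,\qquad \xi=\varphi(t)/t .$$
Then $\mathbb A/\xi=R$, the image of $t$ in $R$ is $\varpi$, and $\xi\equiv t^{p-1}\pmod p$.

We use prismatic Dieudonné theory [ALB, §4], evaluated on the prism $(\mathbb A,(\xi))$. It is valid for all $p$. It attaches to a $p$-divisible group $\mathcal G/R$ a finite projective $\mathbb A$-module $N(\mathcal G)$, of rank the height of $\mathcal G$, with a map $\varphi_N:\varphi^*N\to N$. The functor is contravariant, commutes with base change, and has the following properties.

* There is a functorial exact sequence $0\to\mathrm{Lie}(\mathcal G^\vee)\to N/\xi N\to\omega_{\mathcal G}\to0$, which identifies $\omega_{\mathcal G}$ with $\operatorname{coker}\varphi_N$. Here the Breuil–Kisin twist is trivialized by $\xi$.
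* $N(\mathbb Q_p/\mathbb Z_p)=(\mathbb A,\varphi)$, and the map $(\zeta_{p^i}):\mathbb Q_p/\mathbb Z_p\to\mu_{p^\infty}$ identifies $N(\mu_{p^\infty})$ with $t\mathbb A$.

Let $N=N(\mathcal A[p^\infty])$. The generic Tate modules are constant over $\mathcal Y^+$. Put
$$\mathcal T=\mathrm{Hom}(T_p\mathcal A,\mathbb A)=T_p\mathcal A^\vee\otimes\mathbb A .$$
Apply the functor to the homomorphisms $\mathbb Q_p/\mathbb Z_p\to\mathcal A[p^\infty]$ and $\mathcal A[p^\infty]\to\mu_{p^\infty}$. We obtain $O_E$-linear maps
$$e:N\to\mathcal T,\qquad e':\mathcal T\to N,$$
where $e$ commutes with Frobenius and $ee'=t$. The ranks agree, so also $e'e=t$.

By functoriality, the composite $b:\mathcal T/\xi\to N/\xi\to\omega$ is the Hodge–Tate map, up to a constant unit. Likewise $\eta^\vee\to N/\xi\to\mathcal T/\xi$ is the dual of the Hodge–Tate map with target $\eta$. Moreover,
$$b\circ e=\varpi\cdot(\text{the projection }N/\xi\to\omega).\tag{1}$$

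**Lemma 1.** *We have $\varpi\mathcal W\subset\mathcal W^{(p)}$, and $\mathcal W^{(p)}/p$ is globally generated.*

*Proof.* The inclusion holds on $\mathcal Y^+$ by (1), applied to $\mathcal A$ and $\mathcal A^\vee$. It descends by normality. It implies $p^2\mathcal W\subset p\mathcal W^{(p)}$. So $\mathcal W^{(p)}/p$ is a quotient of $\mathcal W^{(p)}/p^2\mathcal W$, which is globally generated by definition. ∎

### 2.2. Local Chern numbers

Let $\alpha$ be a polynomial of degree $n+1-k$ in the Chern classes of some vector bundles on $\mathcal Y$.

Call an $\mathcal O_{\mathcal Y^+}$-module $P$ *admissible* if it is killed by $p$ and is locally the cokernel of a square matrix with nonzero determinant. It suffices to have such presentations over the rings $R$: approximate the matrix modulo $p^2$ and apply Nakayama's lemma.

An admissible module descends to a sheaf of projective dimension at most one on a finite normal cover $\mathcal Y'$. There it has a localized Chern character $\mathrm{ch}^v(P)$, a cycle class on the fibre above $v$ [Fu, §§18.1, 20.1]. With $e_v$ the ramification index of $v$, put
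$$\ell_v(P)=\frac{\deg_{k(v)}\big(\alpha\cap\mathrm{ch}^v_k(P)\big)}{e_v\,[\mathcal Y':\mathcal Y]}\in\mathbb Q .$$
This is unchanged by alterations. If $\mathcal V$ is a vector bundle and $a$ is an algebraic integer dividing $p$ with $a^j/p$ a unit, then flatness gives
$$\ell_v(\mathcal V/a\mathcal V)=\tfrac1j\deg_Y(\mathrm{ch}_{k-1}(\mathcal V)\,\alpha).\tag{2}$$

Let $\mathrm F$ be the absolute Frobenius of $\mathcal Y^+/p$. It induces an isomorphism $\mathcal O/p^{1/p}\to\mathcal O/p$. Hence every module $Q$ killed by $p$ is $\mathrm F^*(Q^{1/p})$ for a unique module $Q^{1/p}$ killed by $p^{1/p}$.

**Lemma 2.** *(i) $\ell_v$ is additive on short exact sequences of admissible modules.*

*(ii) If $Q$ and $Q^{1/p}$ are admissible, then $\ell_v(Q^{1/p})=p^{-k}\ell_v(Q)$.*

*Proof.* On a normal noetherian scheme, the cokernel of an injective square matrix has associated points only in codimension one.

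(i) The sequence descends to a right exact sequence on some $\mathcal Y'$. Injectivity can be checked in codimension one, where $\mathcal Y^+\to\mathcal Y'$ is faithfully flat. Now use the additivity of $\mathrm{ch}^v$.

(ii) At a finite level, write $P=Q^{1/p}$ as the cokernel of an injection of vector bundles. After a normal birational modification, this injection respects complete flags of subbundles. Then $P$ is filtered by sheaves $L_i|_{D_i}$, with $L_i$ line bundles and $D_i$ effective vertical Cartier divisors.

Locally $P=\operatorname{coker}M$ with $M$ triangular. Let $C$ be the cokernel of the entrywise $p$-th power of $M$, so that $C/pC=\mathrm F^*P$. At a point of codimension one we have $P\cong\bigoplus\mathcal O/a_i$ with $a_i\mid p^{1/p}$. So $\mathrm F^*P$ has length $p\cdot\operatorname{length}P$ there. Taking determinants of the triangular matrices shows that $C$ has the same length. Hence $pC=0$ and $C=\mathrm F^*P$.

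It follows that the filtration of $\mathrm F^*P$ induced by the flag has graded pieces $L_i^{\otimes p}|_{pD_i}$. Finally, $\mathrm{ch}^v(L|_D)=e^{c_1(L)}(1-e^{-D})$, whose degree $k$ part is homogeneous of degree $k$ in $(c_1(L),D)$. ∎

### 2.3. The Euler factor

Assume $p\nmid d_E$, and let $\phi\in G$ be the arithmetic Frobenius at $v$.

**Proposition 3.** *For every $\sigma\in I$,*
$$\ell_v\big((\eta_\sigma^{(p)})^\vee/\eta_\sigma^\vee\big)-\ell_v\big(\omega_\sigma/\omega_\sigma^{(p)}\big)=\sum_{j\ge1}\frac{m(\phi^j\sigma)}{p^{jk}}-\frac{m(\sigma)}{p-1}.$$

*Proof.* Since $O_E$ is étale at $p$, each $\rho:O_E\to R$ lifts uniquely to $\mathbb A$. Thus $N=\bigoplus N_\rho$ and $\mathcal T=\bigoplus\mathcal T_\rho$, and Frobenius maps the $\rho$-part to the $\phi\rho$-part.

Let $Q_\rho$ be the cokernel of $e_\rho:N_\rho\to\mathcal T_\rho$ modulo $(p,\xi)$. The cokernel of $e_\rho$ is killed by $t$. Also $t$ divides $p$ modulo $\xi$, and $t$ divides $\xi$ modulo $p$. Therefore
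$$Q_\rho=\operatorname{coker}(e_\rho\bmod\xi)=\operatorname{coker}(e_\rho\bmod p).\tag{3}$$
These modules, and the maps below, commute with shrinking $U$. So they glue on $\mathcal Y^+$. The first description in (3) shows that $Q_\rho$ is admissible.

*Step 1: reduce modulo $p$.* Over $R^\flat$, the composite
$$\varphi^*N_\rho\to N_{\phi\rho}\to\mathcal T_{\phi\rho}$$
is $\varphi^*e_\rho$, and the second map is injective. Taking cokernels and pulling back by $\varphi^{-1}$ gives an exact sequence
$$0\to(\omega_{\phi\rho}/p)^{1/p}\to Q_\rho\to Q_{\phi\rho}^{1/p}\to0 .$$

The outer terms are admissible. Indeed, each is locally the cokernel of a square matrix over $R^\flat$, and is killed by $p^{1/p}$. Lift the reduction of that matrix in $R/p$ to a matrix $M$ over $R$. Then $MM'\equiv p^{1/p}\pmod p$ for some $M'$. So $MM'$ is $p^{1/p}$ times an invertible matrix, and $M$ has the required cokernel.

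Lemma 2 and (2) now give
$$\ell_v(Q_\rho)=p^{-k}\big(m(\phi\rho)+\ell_v(Q_{\phi\rho})\big).$$
Since $I$ is finite, iteration yields
$$\ell_v(Q_\sigma)=\sum_{j\ge1}p^{-jk}m(\phi^j\sigma).\tag{4}$$

*Step 2: reduce modulo $\xi$.* Over $R$, the map $b:\mathcal T_\sigma/\xi\to\omega_\sigma^{(p)}$ is onto. Dually, $(\eta_\sigma^{(p)})^\vee$ is a direct summand of $\mathcal T_\sigma/\xi$. By (1), this summand agrees with the summand $\ker b$ after inverting $p$, so the two are equal.

Hence $e$ maps the sequence $0\to\eta_\sigma^\vee\to N_\sigma/\xi\to\omega_\sigma\to0$ injectively into the exact sequence
$$0\to(\eta_\sigma^{(p)})^\vee\to\mathcal T_\sigma/\xi\to\omega_\sigma^{(p)}\to0 .$$
On the right-hand terms the map is multiplication by $\varpi$. The snake lemma gives
$$0\to(\eta_\sigma^{(p)})^\vee/\eta_\sigma^\vee\to Q_\sigma\to\omega_\sigma^{(p)}/\varpi\omega_\sigma\to0 .$$
So the left side of the proposition equals $\ell_v(Q_\sigma)-\ell_v(\omega_\sigma/\varpi\omega_\sigma)$. Apply (4) and (2). ∎

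## 3. A lower bound for quotients of the Hodge bundle

The next estimate uses Bost's slope method. Its essential feature is that the error is only logarithmic in $r$. Degrees are normalized by the degree of the field, and $h_F$ is the Faltings height.

**Lemma 4.** *There is a constant $C$, depending only on the family and its metric, with the following property. For every $y\in Y(\overline{\mathbb Q})$, every saturated line $T\subset\mathrm{Lie}\,\mathcal B_y$, and every integer $r\ge2$,*
$$\widehat\deg\,\overline T\le\frac{h_F(\mathcal B_y)}r+C\log r .$$

*Proof.* Let $g$ be the relative dimension of $\mathcal B$. Fix a symmetric relatively ample line bundle $\Theta$ on $\mathcal B_Y$, rigidified along zero. Work over a large number field of definition of $y$ and $T$. Give $L=\Theta_y^{3r}$ its rigidified extension to $\mathcal B_y$, and its rigidified metric with translation-invariant curvature.

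Let $\mathcal H=H^0(\mathcal B_y,L)$, with the $L^2$-norms for the Haar probability measures. By Bost [Bo1, Thm. 4.10; Bo2, Thm. 4.2], $\overline{\mathcal H}$ is semistable of slope
$$\mu=-\tfrac12h_F(\mathcal B_y)+\tfrac14\log\operatorname{rk}\mathcal H+\mathrm{const}(g).$$
(Semistability holds because the theta group acts irreducibly by isometries.)

Let $\mathcal H_j$ consist of the sections vanishing to order at least $j$ along the formal one-parameter subgroup tangent to $T$. Since $\Theta_y^3$ is very ample, $L$ separates $r$-jets. So for $0\le j\le r$ the leading coefficient defines a generic isomorphism
$$\kappa_j:\mathcal H_j/\mathcal H_{j+1}\dashrightarrow T^{\otimes-j}.$$

At a finite place, a generator of $T$ is an invariant derivation $\partial$ of the abelian scheme. In a local trivialization of $L$ we have $\kappa_j(s)=\partial^js(0)/j!$. Thus $j!\,\kappa_j$ is integral.

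At an infinite place, $s$ lifts to an entire function $\theta$ on the Lie algebra, with $|s|=|\theta|e^{-rq}$ for a hermitian form $q$ independent of $r$. Since $Y(\mathbb C)$ is compact, the forms $q$ and the period lattices range over compact sets. The mean value inequality therefore gives $|\theta|\le Cr^{g/2}\|s\|_2$ on the ball of radius $C^{-1}r^{-1/2}$ about zero. Cauchy's estimate then gives $\log\|\kappa_j\|\le Cr\log r$.

Combining all places,
$$\widehat\deg(\mathcal H_j/\mathcal H_{j+1})\le-j\,\widehat\deg\,\overline T+Cr\log r .$$
The quotient $\mathcal H/\mathcal H_{r+1}$ has slope at least $\mu$. Averaging over $0\le j\le r$ gives $\mu\le-\frac r2\widehat\deg\,\overline T+Cr\log r$, which proves the lemma. ∎

## 4. The product formula

For an integer $X>|d_E|+1$, perform the construction of §2.1 at all $p\le X$. This gives an alteration $\mathcal Y_X\to\mathcal Y$, finite étale on generic fibres, and vector bundles
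$$\mathcal W^X=\bigcap_{p\le X}\mathcal W^{(p)}.$$
We keep the Hodge metrics. For a $\Sigma$-class $\Psi$, let $\Psi^X$ be the same polynomial in the modified bundles.

**Proposition 5.** *If $n>n_\Sigma$ and $\Psi$ is a $\Sigma$-class of degree $n+1$, then $\Psi^X=O(X^{-1}\log X)$.*

A hermitian $\mathbb Q$-line bundle is *nef* if its curvature is semipositive, its degree on every vertical curve is nonnegative, and all points have nonnegative height. We use two standard facts.

* Intersection numbers of nef hermitian line bundles are nonnegative [Mo, Prop. 2.3].
* Zhang's inequality [Zh, Thm. 5.2]: if $\overline M$ is nef, and is ample on a generic fibre of dimension $\delta$, then
$$\overline M^{\,\delta+1}\le(\delta+1)\,M^\delta\cdot\operatorname{ess.min}(h_{\overline M}).$$

*Proof.* **Step 1: reduction to line bundles.** Let $\pi:\mathbb P(\mathcal W^X)\to\mathcal Y_X$ be the bundle of line quotients, and put $u=\hat c_1(\overline{\mathcal O}(1))$. The class $\pi_*u^{\operatorname{rk}\mathcal W-1+j}$ is the $j$-th Segre polynomial in the arithmetic Chern classes, plus the class of a form attached functorially to the hermitian holomorphic bundle [Mou].

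In a product of total degree $n+1$, these corrections contribute an $(n,n)$-form that is locally pulled back by the period map of $\Sigma$. This form vanishes because $n>n_\Sigma$.

Segre polynomials generate all characteristic classes. So it suffices to bound the top-degree monomials in $u_1,\dots,u_l$ on
$$\mathcal P_X=\mathbb P(\mathcal W_1^X)\times_{\mathcal Y_X}\dots\times_{\mathcal Y_X}\mathbb P(\mathcal W_l^X),$$
for a fixed list of nonzero bundles $\mathcal W_i$ indexed by elements of $\Sigma$. Let $\delta$ be the dimension of its generic fibre. The same rank argument gives
$$(u_1+\dots+u_l)^\delta=0\quad\text{on the generic fibre.}\tag{5}$$

**Step 2: nefness.** Fix a nef hermitian line bundle $\overline{\mathcal L}$ on $\mathcal Y$, with $\mathcal L$ ample and $H^1_{dR}(\mathcal B)\otimes\mathcal L$ globally generated. Write $[a]$ for the trivial bundle metrized so that every point has height $a$. Put $\epsilon=1/X$ and
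$$\overline M_0=\epsilon\overline{\mathcal L},\qquad\overline M_i=u_i+\epsilon\overline{\mathcal L}+[C_0\log X]\quad(1\le i\le l).$$
We claim that these are nef for a constant $C_0$ independent of $X$.

*Curvature.* The Hodge bundles are Griffiths semipositive.

*Fibres above $p\le X$.* Here $u_i$ is nef by Lemma 1.

*Fibres above $p>X$.* Here $\mathcal W_i^X=\mathcal W_i$. Verschiebung maps $H^1_{dR}(\mathcal B)$ onto $\mathrm F^*\omega_{\mathcal B}$, so $\mathrm F^*\mathcal W_i\otimes\mathcal L$ is globally generated on the fibre. Hence $pu_i+\mathcal L$ is nef there, and $1/p<\epsilon$.

*Heights.* We have $h_F(\mathcal B_y)\le C_1(h_{\overline{\mathcal L}}(y)+1)$ for some $C_1\ge1$. Apply Lemma 4 with $r=\lceil C_1X\rceil$. It shows that every line quotient of $\mathcal W_{i,y}$ has degree at least $-\epsilon h_{\overline{\mathcal L}}(y)-O(\log X)$. By Lemma 1, passing to $\mathcal W_i^X$ lowers this degree by an amount between $0$ and
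$$\sum_{p\le X}\frac{\log p}{p-1}=O(\log X).$$
This proves the claim.

**Step 3: the upper bound.** Put $\overline M=\sum_{i=0}^l\overline M_i$. It is ample on the generic fibre, and $M^\delta=O(\epsilon)$ by (5).

Its height function is at most $lC_0\log X$ plus the height attached to $\sum u_i+(l+1)\overline{\mathcal L}$ for the *unmodified* bundles. The latter is a fixed height on a fixed variety, and essential minima are invariant under finite surjective pull-back. So $\operatorname{ess.min}(h_{\overline M})=O(\log X)$. Zhang's inequality gives
$$\overline M^{\,\delta+1}=O(\epsilon\log X).$$

By nonnegativity, every monomial of degree $\delta+1$ in the $\overline M_i$ is $O(\epsilon\log X)$. Likewise, every geometric monomial of degree $\delta$ in the $M_i$ is $O(\epsilon)$.

Now substitute $u_i=\overline M_i-\overline M_0-[C_0\log X]$ and expand. A term with one constant factor is $C_0\log X$ times a geometric monomial. A term with two constant factors vanishes. So every term is $O(\epsilon\log X)$. ∎

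## 5. Proof of Theorem A

We first note that, for $v\mid p$ with $p\nmid d_E$,
$$\mathrm{ch}_k(H_\sigma)\text{ is numerically trivial on the fibre }\mathcal Y_v.\tag{6}$$
Indeed, the Hodge and conjugate filtrations of de Rham cohomology give $\mathrm F^*[H_\rho]=[H_{\phi\rho}]$ in $K_0(\mathcal Y_v)$. Since $\mathrm F^*$ multiplies $\mathrm{ch}_k$ by $p^k$ and $\phi$ has finite order, (6) follows.

**Reduction to $\gamma=1$.** The class $\widehat{\mathrm{ch}}_k(\overline H_\sigma)\beta$ has zero curvature, because its degree exceeds $n_\Sigma$. Its product with $\gamma$ is therefore its arithmetic degree on a cycle underlying $\gamma$ [BGS, §2.3].

By (6), the vertical components of that cycle contribute $\equiv_{d_E}0$. The horizontal components have generic dimension $k+\deg\beta-1>n_\Sigma$, and restriction does not increase the rank of the period map. Replace $\mathcal Y$ by a normal, generically smooth model of such a component. We may thus assume that $\alpha=\beta$ is a $\Sigma$-class and that $n>n_\Sigma$. In particular,
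$$f_\sigma(1)=m(\sigma)=0 .$$

**Comparison of lattices.** Put $H_\sigma^X=\omega_\sigma^X\oplus(\eta_\sigma^X)^\vee$. Then
$$\widehat{\mathrm{ch}}_k(\overline H{}^X_\sigma)\,\alpha^X-\widehat{\mathrm{ch}}_k(\overline H_\sigma)\,\alpha
=\big(\widehat{\mathrm{ch}}_k(\overline H{}^X_\sigma)-\widehat{\mathrm{ch}}_k(\overline H_\sigma)\big)\alpha^X+\widehat{\mathrm{ch}}_k(\overline H_\sigma)(\alpha^X-\alpha).$$
The metrics have not changed. So both differences on the right are vertical classes above primes $p\le X$, given by localized Chern characters.

A prime $p\mid d_E$ contributes $r_p\log p$, with $r_p\in\mathbb Q$ independent of $X$.

For $p\nmid d_E$, the second term contributes nothing by (6). The first contributes $\log p$ times the average over $v\mid p$ of the quantity in Proposition 3, taken with $\alpha^X$ in place of $\alpha$. As $v$ varies, $\phi$ is equidistributed in its conjugacy class $\mathrm{Frob}_p$.

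Write $f_\sigma^*(g)=f_\sigma(g^{-1})$. Let $X\to\infty$ and apply Proposition 5. We obtain
$$\widehat{\mathrm{ch}}_k(\overline H_\sigma)\,\alpha=-\sum_{p\nmid d_E}\sum_{j\ge1}\frac{f_\sigma^*(\mathrm{Frob}_p^{\,j})\log p}{p^{jk}}-\sum_{p\mid d_E}r_p\log p .$$
The series converges because $k\ge2$. The missing Euler factors contribute rational multiples of $\log p$, because $f_\sigma$ is rational-valued. Hence the right side is $\equiv_{d_E}Z(k,f_\sigma^*)$.

**The functional equation.** For each $\chi$ occurring in $f_\sigma$,
$$Z(k,\bar\chi)+Z(1-k,\chi)=-\log\mathfrak f(\chi)+\chi(1)\,b_k ,$$
where $\mathfrak f(\chi)$ is the Artin conductor and $b_k$ depends only on $k$. Multiply by $\langle f_\sigma,\chi\rangle$ and sum over $\chi$.

The last term gives $b_kf_\sigma(1)=0$. In the conductor term, the coefficient of $\log p$ is the inner product of $f_\sigma$ with the induced Artin character at $p$. This is rational, and it vanishes for $p\nmid d_E$. Therefore $Z(k,f_\sigma^*)\equiv_{d_E}-Z(1-k,f_\sigma)$. Since $m(\sigma)=0$, this is (MR).

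The definite case is the special case $\Sigma=\{\sigma,\bar\sigma\}$, $\beta=1$. ∎

## 6. Proof of Theorem B and the corollaries

**Proof of Theorem B.** Put $N=2d_E\deg\lambda$. We use the known case of the trivial character: for even $k$,
$$\widehat{\mathrm{ch}}_k(\overline H)\,\alpha\equiv_N-\Big(\frac{\zeta'(1-k)}{\zeta(1-k)}+\frac12\sum_{j=1}^{k-1}\frac1j\Big)\deg_Y(\mathrm{ch}_{k-1}(\omega)\,\alpha).\tag{7}$$
For principal polarizations this is Köhler's formula [Kö, §4]. The fixed point formula assumed there is now a theorem; see [Ta, MR2]. The general case follows from Zarhin's trick, which gives an isogeny from $(\mathcal A,\lambda)^8$ to a principally polarized abelian scheme, of degree a power of $\deg\lambda$.

The function $\sum_\sigma f_\sigma$ is the constant $\sum_\rho m(\rho)$. So (7) is the sum of (MR) over all $\sigma$. Also, for even $k$, the polarization shows that the statements (MR) for $\sigma$ and $\bar\sigma$ are equivalent modulo $\equiv_N$. It therefore suffices to prove (MR) for all $\sigma$ outside one infinite place $w$.

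In case (a) this is Theorem A.

In case (b) we may assume $\alpha=\prod_w\alpha_w$, where $\alpha_w$ is a $w$-class. Since
$$\sum_w\deg\alpha_w=n+1-k<n=\sum_w n_w,$$
some $w$ has $\deg\alpha_w<n_w$. Take $\Sigma=I\setminus w$, $\gamma=\alpha_w$ and $\beta=\prod_{w'\ne w}\alpha_{w'}$. Then
$$k+\deg\beta=n+1-\deg\alpha_w\ge n-n_w+2\ge n_\Sigma+2 ,$$
so Theorem A applies to every $\sigma\in\Sigma$. ∎

**Models for the corollaries.** In both corollaries $Y$ is projective, and its abelian varieties have potentially good reduction everywhere. In Corollary C, a nonzero torus in the Raynaud extension would make every embedding of $E$ occur in the Lie algebra. In Corollary D, its dimension would be a positive multiple of $4d$, which exceeds $2d$.

Gabber's lemma [De] and de Jong's alterations [dJ] then provide $\mathcal A/\mathcal Y$ as in §1, after replacing $Y$ by an alteration. The ratios in the corollaries are computed on any such model.

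**Proof of Corollary C.** Take $\alpha=1$. The function $m$ is supported on $\{\sigma,\bar\sigma\}$, and $m(\sigma)>0$ because the line bundle $\omega_\sigma$ is ample on the Shimura variety. Let $\mathcal C$ be the conjugacy class of $g$. Then
$$f_{g\sigma}=\frac{m(\sigma)}{|\mathcal C|}\big(1_{\mathcal C}+(-1)^k1_{c\,\mathcal C}\big)=\frac{2m(\sigma)}{|G|}\sum_{\chi(c)=(-1)^k\chi(1)}\overline{\chi(g)}\,\chi .$$
Apply Theorem A to the definite embedding $g\sigma$. ∎

**Proof of Corollary D.** Take $E=F$, with embeddings $\sigma_1,\dots,\sigma_d$. Normalize the Hodge metric by the factor $(2\pi)^{-1}$. Then $\lambda$ identifies $\overline\eta_i$ isometrically with $\overline\omega_i$. The induced metric on $\det\omega$ is the stated one, up to a rational power of $\deg\lambda$.

Enlarge $K$ so that it splits $O_D[1/N]$ at every embedding. Away from $N$, each $\overline\omega_i$ is then a hermitian line bundle tensored with a constant hermitian space of rank two. Put $x_i=\frac12\hat c_1(\overline\omega_i)$. Up to cycles above $N$,
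$$\widehat{\mathrm{ch}}_2(\overline H_i)=2x_i^2,\qquad\hat c_1(\overline\omega)=2\sum_ix_i .$$
On $Y$ we have $x_i^2=0$ numerically, and $V=\deg_Y(x_1\cdots x_d)>0$.

For any monomial $\alpha$ of degree $d-1$ in the $x_j$, Theorem B(b) gives
$$x_i^2\,\alpha\equiv_N\sum_ja_{ij}\deg_Y(x_j\alpha),\qquad a_{ij}=-Z(-1,e_{ij})-\tfrac12\delta_{ij}.$$
Here $e_{ij}(g)$ is the proportion of conjugates of $g$ that send $\sigma_j$ to $\sigma_i$. We have $\sum_je_{ij}=1$, and $\sum_ie_{ii}$ is the permutation character of $F$. Hence
$$S_1:=\sum_ia_{ii}=-\frac{\zeta_F'(-1)}{\zeta_F(-1)}-\frac d2,\qquad S_2:=\sum_{i,j}a_{ij}=-d\,\frac{\zeta'(-1)}{\zeta(-1)}-\frac d2 .$$

In $(\sum_ix_i)^{d+1}$, only the monomials $x_i^2\prod_{l\ne j}x_l$ contribute, and such a monomial has value $a_{ij}V$. Its multinomial coefficient is $(d+1)!/2$ if $i=j$, and $(d+1)!/6$ otherwise. Since $\deg_Y(\sum_ix_i)^d=d!\,V$,
$$\frac{\hat c_1(\overline\omega)^{d+1}}{c_1(\omega)^d}\equiv_N2(d+1)\Big(\frac{S_1}2+\frac{S_2-S_1}6\Big)=(d+1)\,\frac{2S_1+S_2}3 .$$
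This is the stated formula. ∎
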